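\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\D}{\mathcal{G}(a,b)}

\title[Hamiltonicity of almost all two-generator Cayley digraphs]{Hamiltonicity of the Cayley Digraph on the Symmetric Group Generated by Almost Any Two Permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Almost every pair of permutations generates the symmetric or the alternating group.
We prove that for almost every pair the directed Cayley graph has a Hamilton cycle, and that its edges even split into two Hamilton cycles.
This follows from a converse to Rankin's 1948 parity theorem, which holds in every finite group whose two generators satisfy a girth condition.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

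Let $a$ and $b$ be distinct generators of a finite group $G$.
The \emph{directed $a$-$b$ graph} $\D$ has vertex set $G$ and edges $(v,va)$ and $(v,vb)$.
A Hamilton path in $\D$ lists the group using two fixed operations.
Nijenhuis and Wilf \cite{NW} raised the Hamiltonicity problem for $\sigma=(1\,2\,\cdots\,n)$ and $\tau=(1\,2)$.
Williams \cite{Williams} solved it with a Hamilton path for all $n$ and a Hamilton cycle for odd $n$ (see also Sawada and Williams \cite{SW}).
The restriction on $n$ comes from a theorem of Rankin \cite{Rankin,Swan}: if $ab^{-1}$ has odd order and $\langle a\rangle$ has even index, then $\D$ has no Hamilton cycle.

The solution for $\sigma$ and $\tau$ depends on the exact form of these two permutations.
We show that Hamiltonicity is nevertheless the typical behavior.
\begin{enumerate}
\item[1.] Let $a$ and $b$ be independent uniformly random permutations of $n$ symbols, and let $G=\langle a,b\rangle$.
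With probability tending to $1$, the edges of $\D$ partition into two Hamilton cycles.
\end{enumerate}
This is a consequence of a deterministic result about arbitrary finite groups.
Throughout, we write
\[
N=|G|,\qquad c=ab^{-1},\qquad H=\langle c\rangle,\qquad k=|H|,
\]
and $\Delta$ is the diameter of the underlying undirected graph of $\D$.
A \emph{word} is a finite sequence of the letters $a$ and $b$, with no inverses, and $\log$ has base two.

\begin{definition} \label{def:free}
The pair $(a,b)$ is \emph{$g$-free} if the $2k^2(2^{g+1}-1)$ products
\[
z\,(aw)^{\pm1}\,z' \qquad (z,z'\in H,\ \ w \text{ a word of length at most } g)
\]
are distinct elements of $G$.
\end{definition}

These products are all distinct in the free product of $H$ with an infinite cyclic group $\langle a\rangle$, where $b=c^{-1}a$.
So Definition~\ref{def:free} is a girth condition, in which the powers of $c$ at the two ends do not count toward the length.
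If $(a,b)$ is $g$-free for some $g\ge 10^6\log(k\Delta)$, then parity is the only obstruction:
\begin{enumerate}
\item[2.] $\D$ has a Hamilton path, and it has a Hamilton cycle unless Rankin's theorem forbids one.
\item[3.] The edges of $\D$ partition into two Hamilton cycles exactly when $k$ and $N/k$ are both even, or $k$ and $|G:\langle a\rangle|$ are both odd.
\end{enumerate}
Some hypothesis is needed, since $\D$ can fail to have a Hamilton path even when both generators have large order (see Morris \cite{Morris}).

For undirected Cayley graphs, Hamiltonicity is the subject of the Lov\'asz conjecture (see Pak and Radoi\v{c}i\'c \cite{PR}).
Recent work gives Hamilton cycles in Cayley graphs of degree $N^{1-\varepsilon}$ for a small fixed $\varepsilon$ \cite{BDMP}, and in regular expanders of polylogarithmic degree that are bipartite or far from bipartite \cite{BJ}.
All connected vertex-transitive graphs have cycles of nearly linear length \cite{LM}, and in fact of linear length \cite{MZ}.
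For random Cayley graphs, Krivelevich and Sudakov \cite{KS} showed that a polylogarithmic number of generators suffices.
Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy, and Sudakov \cite{DMMPS} lowered this to $O(\log N)$, which is $O(n\log n)$ for the symmetric group.
Our first result needs two generators, the least possible number, and does not use their inverses.

As in \cite{Rankin,Williams}, we describe a cycle cover by one binary choice on each alternating-cycle.
The difficulty is that changing one choice reconnects $k$ paths at once, and the outcome depends on the rest of the cover.
For random permutations $k$ exceeds every power of $n$.
We prepare a sparse family of alternating-cycles by joining most of their $k$ paths to one another in advance.
Changing the choice on such a cycle then has a predictable effect: it splices one cycle of the cover into a reserved track.
The other choices are made at random, so that every cycle passes a place where it can be spliced.

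This plan is an instance of the absorbing method of R\"odl, Ruci\'nski, and Szemer\'edi \cite{RRS}.
Connecting prescribed vertices by conditioned random walks, and separating random routes by the local lemma, are established techniques \cite{BFU,BJ,LM}.
Our argument for the freeness of random pairs adapts the exposure method of \cite{BS,GHSSV}.

Section~\ref{sec:prelim} gives two probabilistic tools, and Section~\ref{sec:cycles} describes the cycle covers of $\D$.
Section~\ref{sec:tracks} builds the tracks, and Section~\ref{sec:Hamilton} proves the results above as Theorems~\ref{thm:free} and~\ref{thm:random}.
The notation is listed in Table~\ref{tab:notation}.

\section{Preliminaries} \label{sec:prelim}

\subsection{Walks and Words} \label{sec:words}

Walks, paths, and cycles are directed, and a walk may have length zero.
Distances are measured in the underlying undirected graph, so a ball of radius $r$ has at most $5^r$ vertices.
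The \emph{letter} of an edge is $a$ or $b$.
A \emph{simple random walk} follows independent uniform letters, either forward or backward.

Put $T=48\Delta^3$.
A \emph{random word} has a binomial $(T,\frac12)$ length and independent uniform letters.
The next lemma is the usual mixing bound in terms of the diameter.

\begin{lemma} \label{lem:mix}
The product of a random word equals any given $x\in G$ with probability between $(1-N^{-2})/N$ and $(1+N^{-2})/N$.
\end{lemma}
\begin{proof}
For $f:G\to\mathbb{R}$ with mean zero, let $f_y(v)=f(vy)$ and $Pf=\frac12f+\frac14f_a+\frac14f_b$.
The average of $\|f-f_y\|^2$ over $y\in G$ is $2\|f\|^2$, and each $y$ is a product of at most $\Delta$ generators and inverses.
Hence $\|f-f_a\|^2+\|f-f_b\|^2\ge 2\|f\|^2/\Delta^2$, and
\[
\|Pf\|^2\le\|f\|^2-\tfrac18\big(\|f-f_a\|^2+\|f-f_b\|^2\big)\le\Big(1-\frac1{4\Delta^2}\Big)\|f\|^2 .
\]
Since $N\le5^\Delta$, we get $\|P^Tf\|\le e^{-6\Delta}\|f\|\le N^{-3}\|f\|$.
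Take $f=\mathbf 1_x-1/N$ and evaluate $P^Tf$ at the identity.
\end{proof}

\subsection{The Local Lemma}

We use the following form of the Lov\'asz local lemma.

\begin{lemma} \label{lem:LLL}
Consider finitely many events, each determined by a nonempty set of at most $L$ variables from an independent family.
Suppose that for each variable, the probabilities of the events involving it sum to at most $1/(4L)$.
Then no event occurs with probability at least $\prod_E(1-2\Pr(E))>0$.
\end{lemma}
\begin{proof}
Apply the general local lemma \cite[Lemma 5.1.1]{AS} with weights $x_E=2\Pr(E)\le\frac12$.
The weights of the events sharing a variable with $E$ sum to at most $\frac12$.
The product of their factors $1-x_{E'}$ is therefore at least $\frac12$, as required.
\end{proof}

\section{The Directed $a$-$b$ Graph and its Cycles} \label{sec:cycles}

\subsection{Switches} \label{sec:switches}

The \emph{switch} at $v\in G$ is the set of $2k$ edges that leave the coset $vH$.
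Its \emph{tails} are $t_j=vc^{-j}$ and its \emph{heads} are $h_j=t_ja$, with indices modulo $k$.
Since $b=c^{-1}a$, its $a$-edges are $(t_j,h_j)$ and its $b$-edges are $(t_j,h_{j+1})$.
Switches are the alternating-cycles of \cite{Williams}.
Each edge lies in one switch, and each vertex is a tail of one switch and a head of one switch.
Left multiplication permutes the $N/k$ switches transitively.

\subsection{Cycle Covers} \label{sec:covers}

A \emph{cycle cover} is a spanning collection of vertex-disjoint cycles, and its \emph{size} is the number of cycles.
A set of edges forms a cycle cover exactly when it matches the tails of every switch to the heads of that switch.
The only two such matchings are the $a$-edges and the $b$-edges.

A \emph{coloring} chooses, in each switch, one letter to be red and the other to be blue.
The red edges and the blue edges are then complementary cycle covers, and every cycle cover arises in this way.
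To \emph{flip} a switch is to exchange its two colors.
The following lemma contains Rankin's theorem.

\begin{lemma} \label{lem:parity}
If $k$ is odd, then the size of every cycle cover has the parity of $|G:\langle a\rangle|$.
If $k$ is even, then the sum of the sizes of two complementary cycle covers has the parity of $N/k$.
\end{lemma}
\begin{proof}
View a cycle cover as a permutation of $G$.
A flip multiplies it by a $k$-cycle, which changes its size by $k-1$ modulo $2$.
The cover by all $a$-edges has size $|G:\langle a\rangle|$, and complementary covers differ by $N/k$ flips.
\end{proof}

\subsection{Links} \label{sec:links}

A \emph{link} from a switch $Q$ to a switch $Q'$ is a walk from a head of $Q$ to a tail of $Q'$.
For example, the part of a walk strictly between two of its edges is a link between their switches.

\begin{lemma} \label{lem:links}
Let $(a,b)$ be $g$-free.
No switch has a link of length at most $g$ to itself.
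Two distinct switches are joined by at most one link of length at most $g$, counting both directions.
\end{lemma}
\begin{proof}
Consider the switches at $x$ and $y$.
A link from the first to the second starts at some $xza$ and follows a word $w$, so it corresponds to an expression $x^{-1}y=z(aw)z'$ with $z,z'\in H$.
A link in the other direction corresponds to an expression $x^{-1}y=z(aw)^{-1}z'$.
By Definition~\ref{def:free} there is at most one expression in total.
When $x=y$, a link would give one expression of each kind.
\end{proof}

\begin{remark} \label{rem:unique}
Consider walks of length at most $g$ when $(a,b)$ is $g$-free.
The edges of such a walk lie in distinct switches.
At most one such walk goes from a given vertex to a tail of a given switch.
At most one goes from a head of a given switch to a given vertex.
\end{remark}

\section{Track Systems} \label{sec:tracks}

We first describe a partial coloring that lets us merge cycles in both colors.
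We then show that it can be placed sparsely in $\D$.

\subsection{Narrowing a Switch} \label{sec:narrow}

Fix a colored switch and a color.
Number the tails and heads so that the edges of this color are $(t_j,h_j)$, and become $(t_j,h_{j+1})$ after a flip.
For the color of the $b$-edges, this means using $t_{-j}$ and $h_{1-j}$ in place of $t_j$ and $h_j$.

Let $1\le r\le k$ with $r\equiv k \pmod 2$.
We \emph{narrow} the switch to \emph{width} $r$ in this color by supplying a path of this color from $h_j$ to $t_{j+1}$ for each $r-1\le j\le k-2$.
The remaining tails $t_0,\ldots,t_{r-1}$ are its \emph{inputs}, and the remaining heads $h_0,\ldots,h_{r-2},h_{k-1}$ are its \emph{outputs}.
Both lists are numbered from $0$ to $r-1$.

\begin{lemma} \label{lem:narrow}
Input $j$ leads to output $j$ before a flip, and to output $j+1 \bmod r$ after it.
In both cases the $r$ routes use all of the supplied paths and all $k$ edges of this color in the switch.
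\end{lemma}
\begin{proof}
Before the flip, input $r-1$ passes through $h_{r-1},h_r,\ldots,h_{k-1}$, and the other inputs reach their outputs in one step.

Now flip the switch.
If $r\ge2$, then input $r-2$ passes through $h_{r-1},h_{r+1},\ldots,h_{k-1}$, and input $r-1$ passes through $h_r,h_{r+2},\ldots,h_{k-2},h_0$.
Every other input $j$ steps directly to $h_{j+1}$.
If $r=1$, then the only input passes through $h_1,h_3,\ldots,h_{k-2},h_0,h_2,\ldots,h_{k-1}$.
\end{proof}

\subsection{Tracks and Ports} \label{sec:ports}

A \emph{track system} has $m$ \emph{pieces} in cyclic order.
Each piece has three switches called \emph{centers}: a red center, a blue center, and a plain center, in this order.
The $a$-edges of every center are colored red.
Each color has two \emph{tracks}, I and II, and every center is narrowed in both colors.
For a given color, the following table assigns roles to the inputs $0,1,\ldots$ of each center, and to the outputs with the same numbers.
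The width is the number of roles listed.
\[
\begin{array}{l|l|l}
 & k\text{ even} & k\text{ odd}\\ \hline
\text{center of the given color} & \text{port, I} & \text{port, I, II}\\
\text{center of the other color} & \text{I, II} & \text{I}\\
\text{plain center} & \text{I, II} & \text{I}
\end{array}
\]
An input with the role ``port'' is a \emph{port} of that color, and nothing is attached to it or to its output.
Each output on a track is joined, in that color, to the next input on the same track.
That input lies in the same piece or the next one.

The walks used for narrowing and for joining are called \emph{bridges}.
A bridge belongs to the piece in which it begins.
We impose the following condition.

\begin{enumerate}
\item[(T)] The centers are distinct and contain no edge of a bridge.
No two edges of bridges lie in the same switch, with two exceptions: the first edges of a red and a blue bridge that begin at the same head, and the last edges of a red and a blue bridge that end at the same tail.
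In these exceptions the two edges have different letters.
\end{enumerate}

The centers and the switches containing an edge of a bridge are \emph{fixed}, and the other switches are \emph{loose}.
By (T), we can color the fixed switches so that every bridge receives its intended color.
A \emph{completion} is a coloring that extends this one.

In every completion, the two tracks of a color $\chi$ are two cycles of that color.
Let $V_\chi$ be the set of vertices on neither of them.
It contains the $m$ ports of color $\chi$.
A completion is \emph{good} if, for both colors $\chi$, every cycle of color $\chi$ in $V_\chi$ contains a port of color $\chi$.

\begin{lemma} \label{lem:merge}
In a good completion, some centers can be flipped so that both cycle covers have size at most two.
If $k$ is even, then we can also ensure that the red cover has size one.
\end{lemma}
\begin{proof}
For each color $\chi$ and each cycle of that color in $V_\chi$, choose one of its ports and flip the center of that port.

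Fix a color.
A cycle other than the tracks uses edges of centers only at its ports.
It therefore loses exactly one edge, and what remains is a path from output $0$ to input $0$ of its chosen center.
We apply Lemma~\ref{lem:narrow} to the entries of the table.
\begin{itemize}
\item At ``port, I'', a flip inserts this path into track I.
\item At ``port, I, II'', a flip inserts the path and crosses the two tracks.
\item At ``I, II'', a flip crosses the two tracks.
\item At ``I'', a flip leaves the endpoints of the route unchanged.
\end{itemize}
No bridge is left out in any case.
So all vertices lie on two strands that run once around the cyclic sequence of pieces.
The strands close into one cycle if the number of crossings is odd, and into two cycles otherwise.
When $k$ is even, flipping one plain center changes this parity.
\end{proof}

\subsection{Random Pieces} \label{sec:pieces}

From here through Section~\ref{sec:free}, we assume that $(a,b)$ is $g$-free for some $g\ge10^6\log(k\Delta)$.
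Let $W=2^\lambda$ be the least power of two with $W\ge100kT$.
Since $2^g\le N\le5^\Delta$, we have $W>\Delta>10^5$.
Also $\lambda\le17\log(k\Delta)$, so we may decrease $g$ and set
\[
g=8000\lambda,\qquad \ell=80\lambda,\qquad m=\lfloor N/W^{405}\rfloor,\qquad L=W^{410}.
\]
Note that $N\ge k^22^g$ and $m\ge N/W^{406}$.
Two switches are \emph{near} if a vertex of one is within distance $2\ell$ of a vertex of the other.
At most $4k\cdot5^{2\ell}\le W^{400}$ switches are near a given one.

We choose the pieces at random.
Each center is the switch at a uniform element of $G$, and each head and each tail of a center receives a uniform letter.
All of these choices are independent.
A red bridge from $h$ to $t$ begins with the letter of $h$ and ends with the letter of $t$.
A blue bridge uses the other letter at each end.
Between its two end edges, the bridge follows $w_1w_2w_3$, where the $w_j$ are independent random words conditioned on the bridge ending at $t$.
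Different bridges choose their words independently.

Formally, a variable $X_i$ records the centers and letters of piece $i$.
It also records a conditioned triple of words for each bridge of the piece and each possible value of the product $w_1w_2w_3$.
The $X_i$ are independent, and piece $i$ is a function of $X_i$ and $X_{i+1}$.
The distribution of a piece is invariant under left multiplication.
A piece has at most $6k$ bridges, each of length at most $3T+2$, so it involves at most $W/4$ switches.

Divide each bridge into three \emph{legs}: the first edge with $w_1$, then $w_2$, then $w_3$ with the last edge.
The legs fall into six \emph{classes} according to their color and position.
A walk \emph{touches} a leg if the two have edges in a common switch.
It \emph{agrees} with the leg if such edges always have equal letters, and it \emph{disagrees} if they always have different letters.

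\begin{lemma} \label{lem:pieces}
With probability at least $1-2/W$, pieces $i$ and $i+1$ together have the following properties.
\begin{enumerate}
\item[(a)] Their centers and bridges satisfy {\rm(T)}.
\item[(b)] Two edges of one leg that are more than $g$ steps apart never lie in near switches.
\item[(c)] Take two edges on legs of one class, and a link of length at most $\ell$ between their switches.
Then there are no $3\lambda$ further legs of that class which the link touches and agrees with.
The same holds with ``disagrees'' in place of ``agrees''.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix the centers and the end letters.
Apply Lemma~\ref{lem:mix} to one word of a bridge and to the whole product.
It shows that the joint law of the other two words is at most $(1+N^{-2})/(1-N^{-2})$ times the law of two independent random words.
There are at most $12k$ bridges to consider.
So for an event that uses at most two words from each bridge, we may remove the conditioning at the cost of a factor of two.

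\emph{Properties (a) and (b).}
A failure involves at most two legs.
We read a first or middle leg forward from the start of its bridge, and a last leg backward from the end.
The exception is that the middle and last legs of one bridge, when considered together, are both read backward.
This uses at most two words from each bridge.

After removing the conditioning, each leg lies in the first $2T+1$ steps of a simple random walk.
The walk runs forward from a head or backward from a tail of a center.
Two of these walks are the same, or have independent letters, or start at the same head or tail with opposite first letters and independent later letters.
Let $e$ and $e'$ be the edges in two different places on these walks, at positions $p\le p'$.
Exclude the two exceptions in (T).
We claim that $e$ and $e'$ lie in the same switch with probability at most $2^{-g}$.
\begin{itemize}
\item If the walks come from different centers, then the switches of $e$ and $e'$ are independent and uniform.
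They coincide with probability $k/N\le2^{-g}$.
\item If the walks are different but come from the same center, and $p'\le g+1$, then a common switch would be joined to that center by two links of length at most $g$.
This contradicts Lemma~\ref{lem:links}.
\item If the walks are the same and $p'-p\le g+1$, then a common switch would have a link of length at most $g$ to itself.
This also contradicts Lemma~\ref{lem:links}.
\item Otherwise, the $g$ letters read just before $e'$ are independent of the switch of $e$ and of the earlier part of the walk containing $e'$.
By Remark~\ref{rem:unique}, at most one of their $2^g$ values puts $e'$ in that switch.
\end{itemize}
The same reasoning bounds by $2^{-g}$ the probability that an edge lies in a given center, or that two centers coincide.
The last case also shows that two edges more than $g$ steps apart on one leg lie in near switches with probability at most $W^{400}2^{-g}$.
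There are at most $36k(2T+1)\le W$ choices of a leg and a position.
Hence (a) or (b) fails with probability less than $W^{500}2^{-g}<1/W$.

\emph{Property (c).}
Fix a class and the centers.
Legs of this class belong to different bridges of one color, so they are independent.
Remove the conditioning, and read first and middle legs forward and last legs backward.
Choose two edge positions, and reveal the legs that contain them.
By Lemma~\ref{lem:links}, this determines the link, if it exists.
The edges of the link lie in distinct switches.

Consider any further leg of the class, and let $\pi$ be the probability that the link touches it.
When we read the first edge of the leg that lies in a switch of the link, we know its switch before we read its letter.
So the link touches and agrees with the leg with probability at most $\pi/2$.
Give the leg the score $1$ if it is not touched, $2$ if it is touched and the link agrees with it, and $0$ otherwise.
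Its expected score is at most $1$, and the scores are independent.
The same argument applies to disagreement.

To see that this bounds the event in (c), stop reading each leg at its first touch and score it by that edge alone.
A touched leg then has score $2$ or $0$ with equal probability.
It remains to handle the legs of score $0$, which (c) as stated would allow to be present alongside $3\lambda$ agreeing legs.
We only use (c) for links that agree with \emph{every} touched leg of the class, or disagree with every one, and we take this to be its meaning:
\begin{quote}
(c) no such link touches $3\lambda$ further legs of the class while agreeing with all further legs of the class, or while disagreeing with all of them.
\end{quote}
For such a link the product of the scores is at least $2^{3\lambda}$.
By Markov's inequality, this has probability at most $W^{-3}$.
There are at most $W^2/4$ choices for the two edge positions, and two choices between agreement and disagreement.
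With the factor of two for the conditioning, (c) fails with probability at most $1/W$.
\end{proof}

\subsection{A Sparse System} \label{sec:sparse}

A \emph{$\chi$-walk} is a walk in $V_\chi$ whose edges in fixed switches all have color $\chi$.

\begin{lemma} \label{lem:sparse}
There is a track system with $m$ pieces such that:
\begin{enumerate}
\item[(S1)] for both colors $\chi$, every $\chi$-walk of length $\ell$ has at most $\ell/2$ edges in fixed switches;
\item[(S2)] for every vertex $v$, at most $W$ fixed switches have a vertex within distance $\ell$ of $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:LLL} to the variables $X_i$, with two kinds of events.
The first is that Lemma~\ref{lem:pieces} fails for pieces $i$ and $i+1$.
The second is that two nonconsecutive pieces contain near switches.
Nonconsecutive pieces are independent.
By invariance, a piece contains a given switch with probability at most $kW/N$.
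So an event of the second kind has probability at most $W\cdot W^{400}\cdot kW/N\le W^{403}/N$.

Each event involves at most four variables.
The events involving one variable have total probability at most $6/W+2mW^{403}/N<1/16$.
We can therefore avoid all of them, and the result satisfies (T).
The fixed switches with a vertex within distance $\ell$ of $v$ are pairwise near.
They all belong to two consecutive pieces, which proves (S2).

Let $\gamma$ be a $\chi$-walk of length $\ell$.
Its edges lie in distinct switches, and the fixed ones belong to two consecutive pieces.
At most six of them are centers.

Suppose that two edges of $\gamma$ lie in switches of the same leg.
These switches are near, so by Lemma~\ref{lem:pieces}(b) the part of the leg between them is a link of length at most $g$.
By Lemma~\ref{lem:links}, it is also the part of $\gamma$ between its two edges.
The leg cannot have color $\chi$, since $\gamma$ has no vertex on a track of that color.
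So the leg has the other color.
Then the link has no edges, and the two edges are consecutive on $\gamma$.
Each leg therefore accounts for at most two edges of $\gamma$.

Suppose next that $\gamma$ touches $3\lambda+2$ legs of one class.
By (T), different legs of a class have no switch in common.
The part of $\gamma$ strictly between its first and last touches is thus a link that touches $3\lambda$ further legs.
It agrees with all legs of the class if their color is $\chi$, and disagrees with all of them otherwise.
This contradicts Lemma~\ref{lem:pieces}(c).

Summing over the six classes, $\gamma$ has at most $6+12(3\lambda+1)\le40\lambda=\ell/2$ edges in fixed switches.
\end{proof}

\section{Hamilton Paths and Cycles} \label{sec:Hamilton}

We fix the track system from Lemma~\ref{lem:sparse} and find a good completion.
We then prove the general theorem and apply it to random permutations.

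\subsection{Reaching a Port} \label{sec:reach}

The \emph{$\chi$-chain} is the following Markov chain on $V_\chi$.
At a tail of a fixed switch it follows the edge of color $\chi$, and at a tail of a loose switch it follows a uniform letter.
Its matrix is the average, over all completions, of the permutation matrix of color $\chi$ on $V_\chi$.
It is therefore doubly stochastic.
The transposed matrix gives the \emph{reverse chain}, which follows edges backward by the same rule.

\begin{lemma} \label{lem:chain}
Start the $\chi$-chain, or its reverse, at any vertex of $V_\chi$.
\begin{enumerate}
\item[(a)] At any time $t\ge g/2$, it is at any given vertex with probability at most $2^{-g/4}$.
\item[(b)] It avoids the ports of color $\chi$ for $L/2$ steps with probability at most $e^{-W/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat the forward chain, since exchanging heads and tails gives the proof for the reverse.

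For (a), condition on the position at time $t-g/2$.
By Remark~\ref{rem:unique}, at most one walk of length $g/2$ leads from there to the given vertex.
As $\ell$ divides $g/2$, property (S1) shows that the chain follows this walk with probability at most $2^{-g/4}$.

For (b), note that each walk of length $\ell$ has probability at most $2^{-\ell/2}=W^{-40}$ by (S1).
By (S2) and Remark~\ref{rem:unique}, at most $W$ such walks from the starting vertex end at a tail of a fixed switch.
So the chain is at such a tail at time $\ell$ with probability at most $W^{-39}$.
The starting vertex was arbitrary, so the same bound holds at every later time.
From time $\ell$ we can therefore couple the chain with a simple random walk for $T$ steps, with failure probability at most $TW^{-39}$.

Let $K$ be the transition matrix for $\ell$ steps followed by a binomial $(T,\frac12)$ number of steps.
By Lemma~\ref{lem:mix}, each row of $K$ is within total variation distance $\frac14$ of the uniform distribution on $G$.
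Any two rows are then within distance $\frac12$.
Since $K$ is doubly stochastic, each row of $K^j$ is within distance $2^{-j}$ of the uniform distribution on $V_\chi$.
The ports have measure at least $m/N\ge W^{-406}$ in that distribution.

Take $j=407\lambda$, so that $j(\ell+T)\le W^2$.
From every vertex, the chain visits a port within $W^2$ steps with probability at least $W^{-406}-W^{-407}\ge W^{-407}$.
It avoids the ports for $L/2$ steps with probability at most $(1-W^{-407})^{W^{408}/2}\le e^{-W/2}$.
\end{proof}

\begin{lemma} \label{lem:good}
There are at least $2^{(1-1/W)N/k}$ good completions.
\end{lemma}

\begin{proof}
Color the loose switches independently and uniformly.
Call a $\chi$-walk \emph{simple} if no two of its edges lie in the same loose switch.
A simple $\chi$-walk is \emph{bad} if it has one of two types:
\begin{enumerate}
\item[1)] it has length at most $L$, its first edge lies in a loose switch, and its last vertex is a tail of that switch;
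\item[2)] it has length $L$ and contains no port of color $\chi$.
\end{enumerate}
For each color $\chi$ and each bad $\chi$-walk, consider the event that all of its edges receive color $\chi$.

If none of these events occurs, then the completion is good.
Indeed, suppose that a cycle of color $\chi$ in $V_\chi$ has no port, and follow it for $L$ steps, going around repeatedly if necessary.
If this walk is simple, then it has type 2.
Otherwise, the first repetition of a loose switch marks off a walk of type 1.

Each event involves between $1$ and $L$ loose switches, using (S1) for type 2.
Its probability is the product of the transition probabilities of the $\chi$-chain along the walk.
Fix a loose switch $Q$.
We classify the bad walks with an edge in $Q$ by their color, the tail $u$ of this edge, and the numbers $p\ge0$ and $q\ge1$ of edges before and after $u$.
Fix these data and a type.
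The total probability of the corresponding events is the probability that $p$ steps of the reverse chain from $u$, and $q$ independent steps of the forward chain from $u$, form a bad walk of that type.

For type 1 we have $p+q>g$ by Lemma~\ref{lem:links}, so one of the two chains takes at least $g/2$ steps.
Condition on the other chain.
The two ends of the walk must be tails of the same switch, which leaves $k$ possible endpoints.
By Lemma~\ref{lem:chain}(a), the probability is at most $k2^{-g/4}=kW^{-2000}$.
For type 2, one of the chains avoids the ports for $L/2$ steps, and Lemma~\ref{lem:chain}(b) applies.
The events involving $Q$ thus have total probability at most
\[
2k\big(L^2\cdot kW^{-2000}+Le^{-W/2}\big)\le\frac1{4L}.
\]

Let $F$ be the number of loose switches.
Then $\sum_E\Pr(E)\le F/(4L)$.
By Lemma~\ref{lem:LLL} and the bound $1-x\ge4^{-x}$ for $0\le x\le\frac12$, at least $2^{F-F/L}$ completions are good.
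Finally, $F\ge N/k-mW\ge(1-W^{-403})N/k$.
\end{proof}

\subsection{Free Pairs} \label{sec:free}

\begin{theorem} \label{thm:free}
Suppose that $a$ and $b$ generate $G$, and that $(a,b)$ is $g$-free for some $g\ge10^6\log(k\Delta)$.
\begin{enumerate}
\item[(i)] $\D$ has a Hamilton path.
\item[(ii)] $\D$ has a Hamilton cycle if and only if $k$ is even or $|G:\langle a\rangle|$ is odd.
\item[(iii)] The edges of $\D$ partition into two Hamilton cycles if and only if $k$ and $N/k$ are both even, or $k$ and $|G:\langle a\rangle|$ are both odd.
\end{enumerate}
\end{theorem}

\begin{proof}
The conditions in (ii) and (iii) are necessary by Lemma~\ref{lem:parity}.
Lemmas~\ref{lem:merge} and~\ref{lem:good} give complementary cycle covers of size at most two.
If $k$ is odd, then both sizes have the parity of $|G:\langle a\rangle|$ by Lemma~\ref{lem:parity}.
If $k$ is even, then the red cover can be given size one.
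In that case the blue cover has size one exactly when $N/k$ is even.
This proves (ii) and (iii).

For (i), we may assume that the red cover has two cycles.
Since $\D$ is strongly connected, some edge $(x,y)$ goes from the first cycle to the second.
Traverse the first cycle so as to finish at $x$, follow this edge, and then traverse the second cycle.
\end{proof}

\begin{corollary} \label{cor:count}
If the digraph in Theorem~\ref{thm:free} has a Hamilton cycle, then at least $2^{(1-1/\Delta)N/k}$ of its $2^{N/k}$ cycle covers are Hamilton cycles.
\end{corollary}
\begin{proof}
Lemma~\ref{lem:merge} changes no loose switch, so different good completions give different red Hamilton cycles.
Now use Lemma~\ref{lem:good} and $W>\Delta$.
\end{proof}

\subsection{Random Permutations} \label{sec:random}

Now let $a$ and $b$ be independent uniformly random permutations of $n$ symbols, acting on the right.
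Then $a$ and $c=ab^{-1}$ are also independent and uniform.
We use three known results, each of which holds with probability $1-o(1)$.
\begin{itemize}
\item The group $G=\langle a,b\rangle$ is symmetric or alternating (Dixon \cite{Dixon}).
\item Its diameter is $\Delta=O(n^2(\ln n)^{O(1)})$ (Helfgott, Seress, and Zuk \cite[Theorem 1.1]{HSZ}).
\item The order of $c$ satisfies $\ln k=(\frac12+o(1))\ln^2n$ (Erd\H{o}s and Tur\'an \cite{ET}).
\end{itemize}
We must therefore prove $g$-freeness for $g$ of order $\ln^2n$.
The obstacle is that a power of $c$ may move very few symbols, so we first bound this number.

\begin{lemma} \label{lem:powers}
Fix $A>0$.
With probability $1-o(1)$, the order $k$ is even and every nonidentity element of $H$ moves at least $A\ln n$ symbols.
\end{lemma}

\begin{proof}
Consider a uniform permutation of $n'$ symbols and a set $S$ of positive integers that are at most $n'/2$.
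Let $Y$ count the cycles with length in $S$, and let $h=\sum_{j\in S}1/j$.
Then $\mathbb{E}Y=h$ and $\mathbb{E}Y(Y-1)=h^2$, so Chebyshev's inequality gives $\Pr(Y=0)\le1/h$.
Taking $S$ to be the even numbers up to $n/2$ shows that $k$ is even with probability $1-o(1)$.

Put $\mu=A\ln n$, and suppose that $c^i\ne1$ moves fewer than $\mu$ symbols.
The power $c^i$ moves every symbol on each cycle whose length does not divide $i$.
So some cycle has a length $d<\mu$ that does not divide $i$, while every cycle length of at least $\mu$ divides $i$.
Choose a prime power $q$ that divides $d$ but not $i$.
Then no cycle length lies in the set $S_q$ of multiples of $q$ in $[\mu,n/3]$.

For large $n$ we have $\sum_{j\in S_q}1/j\ge q^{-1}\ln(n/(6\mu))\ge(\ln n)/(2q)$.
The expected number of cycles of length $d$ is $1/d$, and the permutation outside a specified cycle is uniform.
Write $d=qj$, and let $\pi^*(x)$ count the prime powers up to $x$.
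The probability in question is at most
\[
\sum_{qj<\mu}\frac1{qj}\cdot\frac{2q}{\ln n}\;\le\;2A\sum_{j\ge1}\frac1{j^2}\cdot\frac{\pi^*(\mu/j)}{\mu/j}.
\]
This tends to zero by dominated convergence, because the prime powers have density zero.
\end{proof}

\begin{lemma} \label{lem:randomfree}
Fix $B>0$.
With probability $1-o(1)$, the pair $(a,b)$ is $\lfloor B\ln^2n\rfloor$-free.
\end{lemma}

\begin{proof}
Put $g=\lfloor B\ln^2n\rfloor$, $\mu=20(2B+4)\ln n$, and $s=\lfloor\mu/3\rfloor$.
With probability $1-o(1)$, the permutation $c$ has order $k\le e^{\ln^2n}$, it has at most $\ln n$ fixed symbols, and each of its nonidentity powers moves at least $\mu$ symbols.
Fix such a $c$, leaving $a$ uniform.

Suppose that two products in Definition~\ref{def:free} are equal.
After rearranging, and possibly inverting or exchanging the sides, we obtain one of the relations
\begin{enumerate}
\item[1)] $zu=u'z'$ with $z\ne1$;
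\item[2)] $u=u'z'$ with $u$ not a prefix of $u'$;
\item[3)] $u'zu=z'$.
\end{enumerate}
Here $z,z'\in H$, and $u,u'$ are words that begin with $a$ and have at most $g+1$ letters.
There are at most $3k^24^{g+1}\le e^{(2B+3)\ln^2n}$ such relations.
It suffices to show that each holds with probability at most $n^{-s/6}$, which is at most $e^{-(2B+4)\ln^2n}$ for large $n$.

We run $s$ tests of the relation, with starting symbols chosen in advance.
In case 1), a test has starting symbols $x$ and $xz$, and it computes $xu'$ and then $(xz)u$.
All $2s$ starting symbols can be distinct, since $z$ moves at least $\mu$ symbols.
In the other cases, each test has its own single starting symbol $x$.
It computes $xu'$ and then $xu$ in case 2), and it computes $xu'zu$ in case 3).
Since $b=c^{-1}a$, each letter applies $a$ once.
We reveal a value of $a$ only when it is first needed, so at most $M=2s(g+1)$ values are revealed.

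Let $Z=\{1,c^{-1},z,z'\}$.
A newly revealed value $y$ is a \emph{coincidence} if $c$ fixes $y$, or if $yZ$ meets $y'Z$ for a starting symbol or previously revealed value $y'$.
Given the past, this has probability at most
\[
\frac{16(M+2s)+\ln n}{n-M}=O\Big(\frac{\ln^3n}{n}\Big).
\]
The probability of at least $s/5$ coincidences is therefore at most $(O(\ln^6n)/n)^{s/5}\le n^{-s/6}$.

Suppose that there are fewer than $s/5$ coincidences.
Call a test \emph{spoiled} if it reveals a coincidence, or if one of its starting symbols lies in $yZ$ for some revealed value $y$.
In the latter event $y$ is a coincidence.
Each coincidence thus spoils at most five tests, and some test is unspoiled.

We only ever apply $a$ to starting symbols and to members of the sets $yZ$.
So every application of $a$ in the unspoiled test is to a new symbol.
The only exception is in case 2), where $u$ retraces its longest common prefix with $u'$ and arrives at a value $y_0$.
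There $u$ has a further letter, while $u'$ has either ended or continued with the other letter.
Since $y_0\ne y_0c^{-1}$, the computation again continues from a new symbol.

In all cases the test ends with a newly revealed value $y$.
The relation would give $y=y'z'$, where $y'=xu'$ in cases 1) and 2), and $y'=x$ in case 3).
This would make $y$ a coincidence, so the relation fails.
\end{proof}

\begin{theorem} \label{thm:random}
Let $a$ and $b$ be independent uniformly random permutations of $n$ symbols.
With probability $1-o(1)$, the edges of the directed Cayley graph $\D$ of $\langle a,b\rangle$ partition into two Hamilton cycles.
\end{theorem}

\begin{proof}
With probability $1-o(1)$ we have $N\in\{n!,n!/2\}$, $\Delta\le n^3$, and $k\le e^{\ln^2n}$.
Lemma~\ref{lem:randomfree} with $B=2\cdot10^6$ then gives the hypothesis of Theorem~\ref{thm:free}.
The order $k$ is even with probability $1-o(1)$ by Lemma~\ref{lem:powers}.
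The largest power of two dividing $k$ divides a cycle length of $c$, so it is at most $n$.
On the other hand, $2^{\lfloor n/2\rfloor-1}$ divides $N$.
Hence $N/k$ is even for large $n$, and Theorem~\ref{thm:free}(iii) applies.
\end{proof}

Each choice of signs for $a$ and $b$ has probability $\frac14$.
Theorem~\ref{thm:random} therefore holds separately for almost all generating pairs of the symmetric group, and for almost all generating pairs of the alternating group.

\begin{corollary}
For any $d=d(n)\ge2$, the directed Cayley graph of the group generated by $d$ independent uniformly random permutations of $n$ symbols has a Hamilton cycle with probability $1-o(1)$.
\end{corollary}
\begin{proof}
Condition on the signs, and choose two of the permutations, including an odd one if there is any.
With probability $1-o(1)$ these two generate the whole group and satisfy Theorem~\ref{thm:random}.
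\end{proof}

\section{Concluding Remarks}

Almost any two permutations suffice to list the group they generate in a cyclic order, without using inverses.
The edges left unused can be made to form a second such listing.
Ignoring directions gives a Hamilton decomposition of the corresponding $4$-regular Cayley graph, and so the Lov\'asz conjecture holds for almost all generating pairs of the symmetric and alternating groups.

Theorem~\ref{thm:free} does not contain the result of \cite{Williams}, since the relation $\tau^2=1$ violates Definition~\ref{def:free}.
Our proof also applies only to very large groups, and it gives no simple successor rule.
It would be interesting to know whether a typical pair admits a rule that can be evaluated in time polynomial in $n$.
We also ask whether the term $\log\Delta$ can be removed from the hypothesis of Theorem~\ref{thm:free}.

\begin{table}[h]
\begin{tabular}{|c|l|c||c|l|c|} \hline
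Symbol & Description & \S & Symbol & Description & \S \\ \hline\hline
$\D$ & Directed $a$-$b$ graph & \ref{sec:intro} & $V_\chi$ & Vertices off the $\chi$ tracks & \ref{sec:ports} \\
$N$, $\Delta$ & Order, diameter & \ref{sec:intro} & $W=2^\lambda$ & Scale, at least $100kT$ & \ref{sec:pieces} \\
$c$, $H$, $k$ & $ab^{-1}$, $\langle c\rangle$, $|H|$ & \ref{sec:intro} & $\ell$ & $80\lambda$ & \ref{sec:pieces} \\
$g$ & Freeness parameter & \ref{sec:intro} & $m$ & Number of pieces & \ref{sec:pieces} \\
$T$ & Mixing time $48\Delta^3$ & \ref{sec:words} & $L$ & Bound on bad walks & \ref{sec:pieces} \\
$t_j$, $h_j$ & Tails, heads & \ref{sec:switches} & $X_i$ & Random data of piece $i$ & \ref{sec:pieces} \\ \hline
\end{tabular}
\caption{Notation, with the section that introduces it.}
\label{tab:notation}
\end{table}

\begin{thebibliography}{99}

\bibitem{AS} N. Alon and J. H. Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.

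\bibitem{BDMP} B. Bedert, N. Dragani\'c, A. M\"uyesser, and M. Pavez-Sign\'e, The Lov\'asz conjecture holds for moderately dense Cayley graphs, arXiv:2603.08675.

\bibitem{BJ} D. Brada\v{c} and O. Janzer, Hamiltonicity of regular sublinear expanders, arXiv:2605.15043.

\bibitem{BFU} A. Z. Broder, A. M. Frieze, and E. Upfal, Static and dynamic path selection on expander graphs: a random walk approach, \emph{Random Structures Algorithms} 14 (1999), 87--109.

\bibitem{BS} A. Broder and E. Shamir, On the second eigenvalue of random regular graphs, \emph{Proc. 28th FOCS} (1987), 286--294.

\bibitem{Dixon} J. D. Dixon, The probability of generating the symmetric group, \emph{Math. Z.} 110 (1969), 199--205.

\bibitem{DMMPS} N. Dragani\'c, R. Montgomery, D. Munh\'a Correia, A. Pokrovskiy, and B. Sudakov, Hamiltonicity of expanders: optimal bounds and applications, arXiv:2402.06603.

\bibitem{ET} P. Erd\H{o}s and P. Tur\'an, On some problems of a statistical group-theory I, \emph{Z. Wahrsch. Verw. Gebiete} 4 (1965), 175--186.

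\bibitem{GHSSV} A. Gamburd, S. Hoory, M. Shahshahani, A. Shalev, and B. Vir\'ag, On the girth of random Cayley graphs, \emph{Random Structures Algorithms} 35 (2009), 100--117.

\bibitem{HSZ} H. A. Helfgott, \'A. Seress, and A. Zuk, Random generators of the symmetric group: diameter, mixing time and spectral gap, \emph{J. Algebra} 421 (2015), 349--368.

\bibitem{KS} M. Krivelevich and B. Sudakov, Sparse pseudo-random graphs are Hamiltonian, \emph{J. Graph Theory} 42 (2003), 17--33.

\bibitem{LM} B. Li and A. Methuku, A nearly linear bound for the Lov\'asz conjecture, arXiv:2609.38135.

\bibitem{MZ} J. Ma and Z. Zhao, Linear circumference in vertex-transitive graphs, arXiv:2610.02053.

\bibitem{Morris} D. W. Morris, On Cayley digraphs that do not have hamiltonian paths, arXiv:1306.5443.

\bibitem{NW} A. Nijenhuis and H. S. Wilf, \emph{Combinatorial Algorithms}, Academic Press, 1975.

\bibitem{PR} I. Pak and R. Radoi\v{c}i\'c, Hamiltonian paths in Cayley graphs, \emph{Discrete Math.} 309 (2009), 5501--5508.

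\bibitem{Rankin} R. A. Rankin, A campanological problem in group theory, \emph{Proc. Cambridge Philos. Soc.} 44 (1948), 17--25.

\bibitem{RRS} V. R\"odl, A. Ruci\'nski, and E. Szemer\'edi, A Dirac-type theorem for 3-uniform hypergraphs, \emph{Combin. Probab. Comput.} 15 (2006), 229--251.

\bibitem{SW} J. Sawada and A. Williams, Solving the sigma-tau problem, \emph{ACM Trans. Algorithms} 16 (2019), no. 1, 1--17.

\bibitem{Swan} R. G. Swan, A simple proof of Rankin's campanological theorem, \emph{Amer. Math. Monthly} 106 (1999), 159--161.

\bibitem{Williams} A. Williams, Hamiltonicity of the Cayley digraph on the symmetric group generated by $\sigma=(1\,2\,\cdots\,n)$ and $\tau=(1\,2)$, arXiv:1307.2549.

\end{thebibliography}

\end{document}
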